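\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\codim}{\operatorname{codim}}

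\begin{document}

\title{Double MV Cycles and the Atiyah-Jones Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Atiyah-Jones conjecture predicts that the moduli space $M_k$ of framed instantons of charge $k$ on $S^4$ approximates the triple loop space of the structure group in a range of degrees that grows with $k$. It is known for the classical groups, in a range of about $k/2$. We prove it for every simple group $G$, including the exceptional ones. More precisely, the Atiyah-Jones map is $(\kappa(k+1)-1)$-connected, where $\pi_{\kappa+3}(G)$ is the first nonzero homotopy group after $\pi_3(G)$. This bound is optimal for every $k$, except possibly for $G_2$ and $F_4$. The proof adapts Muthiah's description of the crystal operators on double MV cycles to compare instantons with rational maps to a projective space.
\end{abstract}

\maketitle

\section{Introduction}

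\subsection{Instantons}
Let $G$ be a simple, simply connected complex group, and let $M_k$ be the moduli space of framed instantons of charge $k$ on $S^4$ for its compact form. The space of all framed connections of charge $k$, modulo gauge, has the homotopy type of the component $\Omega^3_kG$ of the triple loop space. Forgetting the instanton equation therefore gives a map
\[
\iota_k: M_k\rightarrow \Omega^3_kG .
\]
By work of Donaldson \cite{Don} (see \cite{Bando} for general groups), $M_k$ is also the moduli space of holomorphic $G$-bundles on $\PP^2$ framed along a line. Atiyah \cite{At} identified these with based holomorphic maps from $\PP^1$ to the loop group. We use this last description throughout.

\subsection{The Atiyah-Jones Conjecture}
All components of $\Omega^3G$ are homotopy equivalent, while the spaces $M_k$ grow with $k$. Atiyah and Jones \cite{AJ} conjectured that $\iota_k$ is an isomorphism on homology and homotopy groups in a range of degrees tending to infinity with $k$, and they raised the problem of determining this range. They worked mainly with $SU(2)$, but the question makes sense for every $G$. The main earlier results are the following.

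\begin{itemize}
\item Taubes \cite{Taubes} and Gravesen \cite{Gr} showed, for general $G$, that a direct limit of the $M_k$ has the homology of $\Omega^3_0G$. This gives no information about any individual $M_k$.

\item Boyer, Hurtubise, Mann and Milgram \cite{BHMM} proved the conjecture for $SU(2)$, in degrees up to $\lfloor k/2\rfloor-2$. They view an instanton as a configuration of labelled poles and estimate the codimension of the loci where poles collide.

\item Tian \cite{Tian} extended this method to the classical groups, again with a range of about $k/2$. Kirwan \cite{Kir} treated $SU(n)$ by geometric invariant theory.

\item When the rank tends to infinity with $k$ fixed, the spaces $M_k$ for the symplectic, unitary and orthogonal groups become $BO(k)$, $BU(k)$ and $BSp(k)$ (see \cite{San,BS}). In that limit $\iota_k$ is $k$-connected, $(2k+1)$-connected and $(4k+3)$-connected respectively.
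\end{itemize}

As far as we know, the conjecture has remained open for the exceptional groups, where there is no ADHM description, and the optimal range has not been determined for any fixed group.

\subsection{Double MV Cycles}
Braverman, Finkelberg and Gaitsgory \cite{BFG} studied based maps from $\PP^1$ to the flag scheme of the affine group of $G$. The irreducible components of the space of maps with a single pole at $0$ are called \emph{double MV cycles}. They computed the dimension of these cycles and gave them the structure of a crystal.

Muthiah \cite{Mut}, extending a formula of Baumann and Gaussent \cite{BG}, made this crystal explicit. Multiplication by a Chevalley subgroup identifies a dense subset of $f_i^nZ$ with the product of an affine space and a dense subset of $Z$. He then recovered the crystal in type A from the valuations of matrix coefficients, a technique that goes back to Kamnitzer \cite{Kam}. Thus the part of a pole lying in a rank one Levi subgroup can be split off, and valuations control what is left. We apply this idea to the topology of $M_k$.

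\subsection{Main Results}
Define an integer $\kappa=\kappa(G)$ by the following table.
\[
\begin{array}{c|cccccccc}
G& Sp_{2n}\ (n\geq1)& SL_n\ (n\geq 3)& G_2& Spin_n\ (n\geq7)& F_4&E_6&E_7&E_8\\ \hline
\kappa&1&2&3&4&5&6&8&12
\end{array}
\]
It is the least positive integer with $\pi_{\kappa+3}(G)\neq0$.

Our first result (Theorem \ref{Main}) is that, for every $G$ and every $k\geq0$,
\[
\iota_k:M_k\rightarrow\Omega^3_kG\quad\text{is $\bigl(\kappa(k+1)-1\bigr)$-connected.}
\]
This proves the Atiyah-Jones conjecture for all simple groups. For $E_8$, for instance, the map is $(12k+11)$-connected. For the classical groups it shows that the ranges $k$, $2k+1$ and $4k+3$ found in infinite rank already hold in every rank covered by the table. In the original case of $SU(2)$, the map $\iota_k$ is $k$-connected.

Our second result (Theorem \ref{Sharp}) is that this bound cannot be improved, for any $k$, when $G$ is not of type $G_2$ or $F_4$.

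\subsection{Heuristic Motivation}
Every element of the crystal $B(\infty)$ is uniquely of the form $f_0^nb$ with $e_0b=0$. Geometrically, this suggests that an instanton consists of a rational function of degree $n$ and a residual instanton of charge $k-n$. Rational functions satisfy Segal's stability theorem \cite{Seg}, and a large residual part should occur only in large codimension.

Rational functions are stable only in degrees up to $n$, which is too little for most groups. So we replace the node $0$ by a chain of $m$ nodes starting at $0$. Rational functions are then replaced by maps to $\PP^m$, whose stable range has slope $2m-1$. The codimension estimate keeps improving until the chain reaches a fork or a multiple edge of the affine diagram. The number $\kappa$ records where this happens. Our stratification is modelled on Segal's stratification of tuples of polynomials by their common roots.

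\subsection{Remarks on Open Problems}
We do not determine the optimal range for $G_2$ and $F_4$ when $k>0$. It would also be interesting to find the optimal range for ruled surfaces, where the conjecture for $SU(2)$ is due to Hurtubise and Milgram \cite{HM}. Our method needs a family of rational curves, and it says nothing about general four-manifolds.

\subsection{Organization of the Paper}
Section 2 collects the results that we quote. In section 3 we stratify $M_k$ and prove a product formula for the strata. In section 4 we bound their codimension using valuations and the dimension of double MV cycles. In section 5 we deduce the stable range and prove that it is optimal.

\section{Preliminary Notions}

\subsection{Terminology}
Varieties are complex and carry the classical topology. Locally closed subvarieties have the reduced structure. An {\bf affine bundle} is a torsor under a vector bundle.

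A map is {\bf $r$-connected} if it is bijective on $\pi_d$ for $d<r$ and surjective on $\pi_r$. If an inclusion $W\subset X$ is $r$-connected, then $H_d(X,W;\cE)=0$ for $d\leq r$ and every local system $\cE$ of abelian groups. If $X$ is a complex manifold of pure dimension $\nu$ and $W$ is open, Poincar\'e-Lefschetz duality gives
\begin{equation}\label{duality}
H_d(X,W;\cE)\cong H_c^{2\nu-d}(X\setminus W;\cE).
\end{equation}

\subsection{The Affine Group and Its Flag Schemes}
Let $\widehat G$ be the formal untwisted affine Kac-Moody group of $G$, and let $\fg$ be the Lie algebra of $G$. We number the set $I\ni0$ of affine Dynkin nodes as in Bourbaki. We write $(a_{ij})$ for the Cartan matrix, $\Lambda_i$ for the fundamental weights, $E_i,F_i$ for the Chevalley generators, and $x_0(c)=\exp(cE_0)$. Let $N$ be the pro-unipotent subgroup given by the positive roots. Let $U\subset N$ be the normal subgroup given by the roots that involve $\alpha_0$, so that $N=U\rtimes(N\cap G)$.

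Let $V$ be the irreducible integrable module of lowest weight $-\Lambda_0$, with lowest vector $v_0$. Let $\overline V$ be the product of its weight spaces. The {\bf thick Grassmannian} $\cY$ is the Kashiwara flag scheme of the parabolic with Levi nodes $I\setminus\{0\}$. It is a closed subscheme of $\PP(\overline V)$ with base point $y_0=[v_0]$. The map $u\mapsto uy_0$ identifies $U$ with the open subset where the $v_0$-coordinate is nonzero.

The full Kashiwara flag scheme $\B$ is a bundle over $\cY$ whose fiber is the flag variety of $G$. It is covered by the Weyl group translates of its big cell, which is a copy of $N$. See \cite[Section 2]{BFG} for these facts.

\subsection{Instantons as Based Maps}
By \cite{At} and \cite[Sections 2 and 3]{BFG}, $M_k$ is the space of maps $\PP^1\rightarrow\cY$ of degree $k$ that send $\infty$ to $y_0$. It is a smooth variety of pure dimension $2h^\vee k$, where $h^\vee$ is the dual Coxeter number.

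Let $t$ be the coordinate on $\Aff^1\subset\PP^1$. We write a point of $M_k$ as an element $\phi\in U(\C(t))$ with $\phi(\infty)=1$. The coordinates of $\phi v_0$ have a monic least common denominator $Q_\phi$ of degree $k$. Equivalently, $Q_\phi\phi v_0$ has polynomial coordinates with no common zero. We call the roots of $Q_\phi$ the {\bf poles} of $\phi$. For $X\subset M_k$ and $\Delta\subset\C$, let $X(\Delta)$ be the set of $\phi\in X$ whose poles all lie in $\Delta$.

We will use the {\bf factorization} property \cite[Section 2]{BFG}. Let $\Delta,\Delta'\subset\C$ be disjoint open sets. For $\phi_1\in M_k(\Delta)$ and $\phi_2\in M_l(\Delta')$, there is a unique $\phi=\phi_1*\phi_2\in M_{k+l}(\Delta\cup\Delta')$ such that $\phi\phi_1^{-1}$ is regular on $\Delta$ and $\phi\phi_2^{-1}$ is regular on $\Delta'$. We have $Q_\phi=Q_{\phi_1}Q_{\phi_2}$. This identifies $M_k(\Delta)\times M_l(\Delta')$ with the open set of maps having $k$ poles in $\Delta$ and $l$ poles in $\Delta'$.

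\subsection{The Dimension of Double MV Cycles}
For $\beta=(\beta_i)\in\Z_{\geq0}^I$, put $|\beta|=\sum_i\beta_i$. Let $X^\beta$ be the space of based maps $\PP^1\rightarrow\B$ of degree $\beta$. For $\psi\in X^\beta$, the lowest weight coordinate of the $i$-th fundamental module pulls back to a monic polynomial $Q_i$ of degree $\beta_i$. Let $\Aff^\beta$ be the affine space of such tuples of polynomials, and let
\[
\varpi:X^\beta\rightarrow\Aff^\beta,\qquad\psi\mapsto(Q_i)_{i\in I}.
\]
The double MV cycles are the components of the fiber over $(t^{\beta_i})_{i \in I}$. By factorization, every fiber of $\varpi$ is a product of fibers of this kind.

\begin{Theorem}[\cite{BFG}]\label{BFGdim}
The variety $X^\beta$ is smooth of pure dimension $2|\beta|$, and the fibers of $\varpi$ have dimension $|\beta|$.
\end{Theorem}

The second assertion is Conjecture 2.27 of \cite{BFG}, which is proved in section 15 of that paper for the affine algebras considered here.

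\subsection{Adding a Pole}
Fix $m\geq1$, and let $\Rat_n=\Rat_n(\PP^m)$ be the space of $m$-tuples $a\in\C(t)^m$ that vanish at $\infty$ and whose monic least common denominator $Q_a$ has degree $n$. It is the space of based maps $\PP^1\rightarrow\PP^m$ of degree $n$, and it is smooth of dimension $(m+1)n$. We define $\Rat_n(\Delta)$ as for $M_k$. From now on,
\[
\Delta=\{|t|<1\},\qquad \Delta'=\{|t-3|<1\}.
\]

\begin{Lemma}\label{shrink}
Let $X$ be a locally closed subvariety of $M_k$ or $\Rat_k$ that is stable under dilations of $t$. Then $X(\Delta)\subset X$ is a homotopy equivalence, and $H_c^*(X\setminus X(\Delta);\cE)=0$ for every local system $\cE$.
\end{Lemma}

\begin{proof}
The largest modulus $\mu$ of a pole is a continuous function that is homogeneous under dilations. Dilating by $(1+s\mu)^{-1}$, for $0\leq s\leq1$, deforms $X$ into $X(\Delta)$ and preserves $X(\Delta)$. The complement of $X(\Delta)$ is homeomorphic to $\{\mu=1\}\times[1,\infty)$, and a closed half-line has no compactly supported cohomology.
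\end{proof}

Choose an open ball $O'\subset\Rat_1(\Delta')$ containing $((t-3)^{-1},0,\dots,0)$. Put $R_0=\emptyset$, and for $n\geq1$ put
\[
R_n=\{a_1+a_2\mid a_1\in\Rat_{n-1}(\Delta),\ a_2\in O'\}.
\]
This is an open subset of $\Rat_n$, homotopy equivalent to $\Rat_{n-1}$. Its inclusion is Segal's stabilization map.

\begin{Theorem}[\cite{Seg,CCMM}]\label{Segal}
For $n\geq1$, the inclusion $R_n\subset\Rat_n(\PP^m)$ is $((2m-1)n-1)$-connected.
\end{Theorem}

For $m=1$ this follows from Segal's theorem that $\Rat_n\rightarrow\Omega^2_n\PP^1$ is $n$-connected. For $m\geq2$ the spaces are simply connected, and by \cite{CCMM} the homology of the pair is the reduced homology of the Thom space of a real vector bundle of rank $(2m-1)n$.

In the same way, let $\phi_0=x_0((t-3)^{-1})\in M_1(\Delta')$, and define
\[
s_k:M_{k-1}\simeq M_{k-1}(\Delta)\rightarrow M_k,\qquad\phi\mapsto\phi*\phi_0 .
\]
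Under the maps $\iota_k$, adding a pole corresponds up to homotopy to loop sum with a fixed point of $\Omega^3_1G$. So the telescope $M_\infty$ of the maps $s_k$ has a map $\iota_\infty$ to $\Omega^3_0G$, whose restriction to $M_k$ is a translate of $\iota_k$. We quote the following stable theorem.

\begin{Theorem}[{\cite[Section 7]{Gr}}]\label{Stable}
The map $\iota_\infty:M_\infty\rightarrow\Omega^3_0G$ is an isomorphism on integral homology.
\end{Theorem}

The gauge-theoretic counterpart, in which one grafts on a concentrated instanton, is due to Taubes \cite{Taubes}.

\section{A Baumann-Gaussent Formula for Instantons}

\subsection{Chains}

\begin{Definition}
A {\bf chain} is a sequence $J=(j_1,\dots,j_m)$ of nodes with $j_1=0$ whose full subdiagram is of type $A_m$, with the nodes in this order.
\end{Definition}

Fix a chain $J$, and let $L\cong SL_{m+1}$ be the corresponding subgroup of $\widehat G$. Put $v_p=E_{j_p}v_{p-1}$ for $1\leq p\leq m$. The vectors $v_0,\dots,v_m$ span a standard representation $V_J$ of $L$.

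Grade the root lattice by the sum of the coefficients of the simple roots outside $J$. For $i\geq1$, let $\fn_i$ be the sum of the root spaces of degree $i$. It is a finite-dimensional $L$-module. Let $N_i\subset N$ be the subgroup given by the roots of degree at least $i$. The group $L$ normalizes each $N_i$, and $N_i/N_{i+1}=\fn_i$ is central in $N_1/N_{i+1}$. Since $V_J$ is the lowest graded piece of $V$, the projection $\pr:\overline V\rightarrow V_J$ commutes with $L$ and is invariant under $N_1$.

We have $U=U'\rtimes A$, where $U'=U\cap N_1$ and $A=U\cap L$. We identify $A$ with the additive group $\C^m$ by $av_0=v_0+\sum_pa_pv_p$. The quotient homomorphism $\ba:U\rightarrow A$ satisfies
\[
\pr(uv_0)=\ba(u)v_0 .
\]

\subsection{The Stratification}
Let $\phi\in M_k$. Then $\ba(\phi)$ lies in $\Rat_n(\PP^m)$ for some $n\leq k$, and
\[
D_\phi=Q_\phi/Q_{\ba(\phi)}
\]
is the monic greatest common divisor of the coordinates of $\pr(Q_\phi\phi v_0)$. In other words, $D_\phi$ records the valuation of this vector at every point of $\Aff^1$.

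\begin{Definition}
For $r+n=k$, let $M_{r,n}=\{\phi\in M_k\mid\deg D_\phi=r\}$. We write
\[
\Phi_r=\Phi_r^J=M_{r,0}=\{\phi\in M_r\mid\ba(\phi)=0\}.
\]
\end{Definition}

The degree of $D_\phi$ is upper semicontinuous. So the $M_{r,n}$ are locally closed, $M_{0,k}$ is open, and $\Phi_k$ is closed. On $M_{r,n}$, both $D_\phi$ and $\ba(\phi)\in\Rat_n$ depend algebraically on $\phi$. Since $\ba$ is a homomorphism, we have
\begin{equation}\label{additive}
\ba(\phi_1*\phi_2)=\ba(\phi_1)+\ba(\phi_2),\qquad D_{\phi_1*\phi_2}=D_{\phi_1}D_{\phi_2}.
\end{equation}

\subsection{The Product Formula}
The next proposition plays the role of the crystal operator formula of \cite{BG,Mut}. We replace the rank one Levi subgroup by $L$, and we allow the poles to move. It is important that the poles of $\ba(\phi)$ may collide with the roots of $D_\phi$.

\begin{Proposition}\label{product}
There is an integer $e\geq0$, depending only on $G$ and $J$, with the following property. Every point of $\Rat_n$ has a Zariski open neighborhood $S$ and a morphism
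\[
\rho:M_{r,n}\cap\ba^{-1}(S)\rightarrow\Phi_r\times S,\qquad\phi\mapsto(\phi',\ba(\phi)),
\]
such that $Q_{\phi'}=D_\phi$ and $\rho$ is a composite of finitely many affine bundles of total rank $en$.
\end{Proposition}

\begin{proof}
For $a\in\Rat_n$, the vector $Q_aav_0\in V_J[t]$ is unimodular and has a monic entry. By Horrocks' theorem \cite[XXI, \S3]{Lang}, on a suitable affine neighborhood $S$ there is a morphism $\ell:S\times\Aff^1\rightarrow L$ with
\[
\ell v_0=Q_aav_0 .
\]
We describe the constructions below on points. They involve only division by monic polynomials, so they work in families.

\emph{Step 1: removing the Levi part.} Let $\phi\in M_{r,n}$, with $a=\ba(\phi)\in S$ and $D=D_\phi$. The vector $w=\ell^{-1}Q_\phi\phi v_0$ has polynomial coordinates with no common zero. It defines a map $\Aff^1\rightarrow\cY$, and $\pr(w)=Dv_0$. Hence $w=Duv_0$ for a unique $u\in U'(\C[t,D^{-1}])$.

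The ring $\C[t,D^{-1}]$ is the direct sum of $\C[t]$ and the functions vanishing at $\infty$. Since $U'$ is pro-unipotent, there is a unique factorization
\[
u=g\phi',\qquad g\in U'(\C[t]),\quad\phi'(\infty)=1 .
\]
The vector $D\phi'v_0=g^{-1}w$ again has polynomial coordinates with no common zero. So $\phi'\in\Phi_r$ and $Q_{\phi'}=D$. This defines $\rho$.

Conversely, let $(\phi',a)\in\Phi_r\times S$ and $g\in U'(\C[t])$. The vector $\ell gQ_{\phi'}\phi'v_0$ defines a map $\Aff^1\rightarrow\cY$, and its projection to $V_J$ is $Q_{\phi'}Q_aav_0$. This map comes from a point of $\rho^{-1}(\phi',a)$ if and only if it extends to $\infty$ with value $y_0$.

We restate this condition. Let $P\subset L$ be the stabilizer of $y_0$, so that $L/P=\PP^m$. Then $p=a^{-1}\ell$ takes values in $P$. Put $\cA=U'y_0$. Since $N_1=U'(N_1\cap G)$ and $G$ fixes $y_0$, we have $\cA=N_1y_0$. Therefore $P$ acts on $\cA$. Call a $\C((t^{-1}))$-point of a pointed affine scheme \emph{small} if it is regular at $\infty$ and takes the base point as its value there. As $a$ is small, the condition on $g$ is
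\begin{equation}\label{small}
pg\phi'y_0\ \text{ is a small point of }\cA .
\end{equation}
We have thus identified $M_{r,n}\cap\ba^{-1}(S)$ with the space of triples $(\phi',a,g)$ satisfying \eqref{small}.

\emph{Step 2: solving \eqref{small}.} Put $U'_{(i)}=U'/(U'\cap N_{i+1})$ and $\cA_i=N_{i+1}\backslash\cA$. The group $U'_{(i)}$ acts simply transitively on $\cA_i$, and $\cA$ is the inverse limit of the $\cA_i$. Because $\fn_i$ is central in $N_1/N_{i+1}$, the map $\cA_i\rightarrow\cA_{i-1}$ is a $P$-equivariant torsor under the vector group
\[
\fa_i=\fn_i/(\fn_i\cap\fg).
\]
Here $\fn_i\cap\fg$ is the stabilizer of $y_0$ in $\fn_i$, so it is a $P$-submodule. The kernel of $U'_{(i)}\rightarrow U'_{(i-1)}$ is identified with $\fa_i$.

Let $T_i$ be the space of triples $(\phi',a,g)$ with $g\in U'_{(i)}(\C[t])$ such that $pg\phi'y_0$ is small in $\cA_i$. Thus $T_0=\Phi_r\times S$. Given a point of $T_{i-1}$, lift $g$ to some $\tilde g\in U'_{(i)}(\C[t])$ using exponential coordinates. Then $p\tilde g\phi'y_0$ is the translate of a small point of $\cA_i$ by some $\eta\in\fa_i((t^{-1}))$. The other lifts differ from $\tilde g$ by an element $\xi\in\fa_i[t]$. Such a lift lies in $T_i$ exactly when
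\begin{equation}\label{linear}
p\xi+\eta\in t^{-1}\fa_i[[t^{-1}]] .
\end{equation}

Let $\cV_i$ be the pullback of $L\times^P\fa_i$ along the map $\PP^1\rightarrow\PP^m$ given by $a$. It is trivialized by $\ell$ over $\Aff^1$ and by $a$ near $\infty$. So the linear map
\[
\fa_i[t]\rightarrow\fa_i((t^{-1}))/t^{-1}\fa_i[[t^{-1}]],\qquad\xi\mapsto p\xi,
\]
is a \v Cech complex for $\cV_i(-\infty)$. Since $\fa_i$ is a quotient of the $L$-module $\fn_i$, the bundle $\cV_i$ is a quotient of a trivial bundle. Hence $H^1(\PP^1,\cV_i(-\infty))=0$. The spaces $H^0(\PP^1,\cV_i(-\infty))$ therefore form a vector bundle over $S$, of rank $\deg\cV_i=e_in$, where $e_i$ is the degree of $L\times^P\fa_i$ on a line. By \eqref{linear}, $T_i\rightarrow T_{i-1}$ is a torsor under the pullback of this vector bundle.

For large $i$ we have $\fn_i\cap\fg=0$. Then $\cV_i$ is trivial and $T_i=T_{i-1}$. So the tower is finite, and its limit is the space of solutions of \eqref{small}. We take $e=\sum_ie_i$.
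\end{proof}

\begin{Corollary}\label{strata}
Let $\cE$ be a local system on $M_{r,n}$, and consider $\ba:M_{r,n}\rightarrow\Rat_n$.
\begin{enumerate}
\item The sheaves $R^j\ba_!\cE$ are locally constant.
\item The codimension of $M_{r,n}$ in $M_{r+n}$ equals the codimension of $\Phi_r$ in $M_r$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Restrict to an open ball $S_0\subset S$. The map $\rho$ is an oriented fiber bundle with fiber $\C^{en}$. So $\cE$ is the pullback of a local system $\cE'$ on $\Phi_r$, and $R^j\ba_!\cE$ is constant on $S_0$ with stalk $H_c^{j-2en}(\Phi_r;\cE')$. This proves (1).

The proposition gives $\dim M_{r,n}=\dim\Phi_r+(e+m+1)n$. Taking $r=0$ shows that $e+m+1=2h^\vee$, and (2) follows.
\end{proof}

\section{Valuations and the Codimension of the Strata}

Call a chain $J=(j_1,\dots,j_m)$ {\bf unbranched} if none of $j_1,\dots,j_{m-1}$ has a neighbor outside $J$. The last node $j_m$ then has such a neighbor, because the affine diagram is connected and is not of finite type. Throughout this section $J$ is unbranched.

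We first show that a point of $\Phi_k$ forces many coincidences among the poles of any lift to $\B$.

\begin{Lemma}\label{divisibility}
Let $\psi\in X^\beta$ be a map whose projection $\phi$ to $\cY$ lies in $\Phi_k^J$, and let $\varpi(\psi)=(Q_i)_{i \in I}$. Then $Q_0$ divides $Q_j$ for every $j\in J$, and every root of $Q_0$ is a root of $Q_j$ for some $j\notin J$.
\end{Lemma}

\begin{proof}
Note that $Q_0=Q_\phi$. For $0\leq i\leq m$, consider
\[
w_i=v_0\wedge\dots\wedge v_i\in\textstyle\bigwedge^{i+1}V .
\]
The generators $F_j$ with $j\notin J$ kill $V_J$. Those with $j\in J$ kill $w_i$ because $V_J$ is a standard representation. So $w_i$ is a lowest weight vector, of weight $-\omega_i$, where
\[
\omega_i=(i+1)\Lambda_0-\sum_{p=1}^{i}(i+1-p)\alpha_{j_p}.
\]
Since $J$ is unbranched, we have, modulo the imaginary root,
\[
\omega_i=\Lambda_{j_{i+1}}\quad(i<m),\qquad\omega_m=\sum_{j\notin J}(-a_{j,j_m})\Lambda_j .
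\]

Fix $x\in\Aff^1$, with local ring $\mathcal O_x$. Near $x$, lift $\psi$ to $\gamma=\dot wn$, where $\dot w$ represents a Weyl group element and $n\in N(\mathcal O_x)$. Let $v_p^*$ be the coordinate along $v_p$. The minor
\[
\det\bigl(\langle v_p^*,\gamma v_q\rangle\bigr)_{0\leq p,q\leq i}
\]
is the lowest weight matrix coefficient of $\gamma$ in the irreducible module generated by $w_i$. Its valuation at $x$ is therefore that of $\prod_jQ_j^{\langle\omega_i,\alpha_j^\vee\rangle}$.

All entries of this matrix lie in $\mathcal O_x$. The vector $\gamma v_0$ is a unit multiple of $Q_0\phi v_0$, and $\pr(\phi v_0)=v_0$. So the first column of the matrix is a unit multiple of $(Q_0,0,\dots,0)$. Hence $Q_0$ divides $\prod_jQ_j^{\langle\omega_i,\alpha_j^\vee\rangle}$. The cases $i<m$ give the first assertion, and the case $i=m$ gives the second.
\end{proof}

\begin{Proposition}\label{codim}
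If $J$ is an unbranched chain with $m$ nodes, then $\Phi^J_k$ has codimension at least $mk$ in $M_k$.
\end{Proposition}

\begin{proof}
Let $C$ be an irreducible component of $\Phi_k^J$, and let $\phi\in C$. Viewed as an element of $N(\C(t))$, it defines a rational map to $\B$. This extends to a based map on $\PP^1$, because $\B\rightarrow\cY$ is proper. Let $\beta$ be its degree, and let $q:X^\beta\rightarrow M_k$ be the projection. Then $q^{-1}(C)$ is nonempty. Since $X^\beta$ and $M_k$ are smooth, the dimension theorem for intersections gives
\[
\codim q^{-1}(C)\leq\codim C .
\]

Let $Z\subset\Aff^\be\text{}ta$ be the set of tuples satisfying the conclusions of Lemma \ref{divisibility}. Consider the part of $Z$ where $Q_0$ has exactly $b$ distinct roots. There $Q_0$ depends on $b$ parameters. Each of the $m-1$ polynomials $Q_j$ with $j\in J\setminus\{0\}$ depends on $\beta_j-k$ further parameters. The remaining polynomials have $b$ prescribed roots among them, so they depend on at most $\sum_{j\notin J}\beta_j-b$ parameters. As $\beta_0=k$, we get $\dim Z\leq|\beta|-mk$.

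By Theorem \ref{BFGdim}, $\varpi^{-1}(Z)$ has codimension at least $mk$ in $X^\beta$. It contains $q^{-1}(C)$, so $\codim C\geq mk$.
\end{proof}

\section{The Stable Range}

For each $G$ we choose an unbranched chain $J$ with $m$ nodes, and a chain $J'$ with $m'$ nodes that begins with $J$.
\[
\begin{array}{c|c|c|c|c}
G&J&J'&m&m'\\ \hline
A_1,\ C_n\ (n\geq2)&(0)&J&1&1\\
A_n\ (n\geq2)&(0)&(0,1)&1&2\\
G_2&(0,2)&J&2&2\\
B_n\ (n\geq3),\ D_n\ (n\geq4)&(0,2)&(0,2,1)&2&3\\
F_4&(0,1,2)&J&3&3\\
E_6&(0,2,4)&(0,2,4,3)&3&4\\
E_7&(0,1,3,4)&(0,1,3,4,2)&4&5\\
E_8&(0,8,7,6,5,4)&(0,8,7,6,5,4,2)&6&7
\end{array}
\]
In every case
\[
\kappa=\min(2m,\,2m'-1).
\]
From now on $\ba$, $M_{r,n}$ and $\Phi_r$ refer to the chain $J'$, and $\Rat_n=\Rat_n(\PP^{m'})$. We have $\Phi_r^{J'}\subset\Phi_r^J$. So Corollary \ref{strata} and Proposition \ref{codim} give
\begin{equation}\label{bound}
\codim M_{r,n}\geq mr .
\end{equation}

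Let $O\subset M_{0,1}$ be the preimage of the ball $O'$ under $\ba$. It is open in $M_1$ and contains $\phi_0$. By Proposition \ref{product} it is contractible. For $k\geq1$ put
\[
W_k=M_{k-1}(\Delta)*O .
\]
This is an open subset of $M_k$, and its inclusion is a model for $s_k$.

\begin{Proposition}\label{vanishing}
For every local system $\cE$ on $M_k$, we have $H_d(M_k,W_k;\cE)=0$ for $d<\kappa k$.
\end{Proposition}

\begin{proof}
Let $\nu=\dim M_k$. By \eqref{duality} and the long exact sequences of the stratification, it suffices to show that, whenever $r+n=k$,
\[
H_c^l(M_{r,n}\setminus W_k;\cE)=0\qquad\text{for } l>2\nu-\kappa k .
\]
By \eqref{additive} and factorization, a point $\phi\in M_{r,n}$ lies in $W_k$ if and only if $\ba(\phi)\in R_n$ and all roots of $D_\phi$ lie in $\Delta$. So $M_{r,n}\setminus W_k$ is the disjoint union of a closed part $Y_1$ and an open part $Y_2$:
\begin{align*}
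Y_1&=\{\phi\mid\ba(\phi)\notin R_n\},\\
Y_2&=\{\phi\mid\ba(\phi)\in R_n,\ D_\phi\text{ has a root outside }\Delta\}.
\end{align*}

By Proposition \ref{product}, each fiber of $\ba:Y_2\rightarrow R_n$ is a tower of affine bundles over $\Phi_r\setminus\Phi_r(\Delta)$. By Lemma \ref{shrink}, it has no compactly supported cohomology with coefficients in $\cE$. Hence $H^*_c(Y_2;\cE)=0$.

For $Y_1$, let $\cL^j=R^j\ba_!\cE$. This is a local system on $\Rat_n$ by Corollary \ref{strata}. The Leray spectral sequence and \eqref{duality} give
\[
H_{2(m'+1)n-i}(\Rat_n,R_n;\cL^j)\cong H_c^i(\Rat_n\setminus R_n;\cL^j)\ \Longrightarrow\ H_c^{i+j}(Y_1;\cE).
\]
By Theorem \ref{Segal}, a nonzero term has
\[
i\leq2(m'+1)n-(2m'-1)n .
\]
This also holds, trivially, when $n=0$. The fibers of $\ba$ on $M_{r,n}$ all have the same dimension, which is at most $\nu-mr-(m'+1)n$ by \eqref{bound}. So a nonzero term also has
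\[
j\leq2\nu-2mr-2(m'+1)n .
\]
Adding the two inequalities gives
\[
i+j\leq2\nu-2mr-(2m'-1)n\leq2\nu-\kappa k.\qedhere
\]
\end{proof}

We now pass from homology to homotopy. The treatment of the fundamental group follows the pattern of \cite{Seg}.

\begin{Proposition}\label{connected}
The map $s_k:M_{k-1}\rightarrow M_k$ is $(\kappa k-1)$-connected. Moreover, $\pi_1(M_\infty)$ acts trivially on all homotopy groups of $M_\infty$.
\end{Proposition}

\begin{proof}
The space $M_0$ is a point. So the case $d=0$ of Proposition \ref{vanishing} shows that every $M_k$ is connected. Suppose that $\kappa k\geq2$. Taking $d=1$ and $\cE=\Z[\pi_1(M_k)]$, we see that the preimage of $W_k$ in the universal cover of $M_k$ is connected. So $s_k$ is surjective on $\pi_1$.

If $\kappa\geq2$, it follows that all the $M_k$ are simply connected. The proposition then follows from the relative Hurewicz theorem.

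Suppose that $\kappa=1$. The Zariski open subset $M_{0,1}\subset M_1$ is homotopy equivalent to $\Rat_1(\PP^1)\simeq S^1$. So $\pi_1(M_1)$ is generated by the loop
\[
\phi_\theta=x_0\bigl(e^{\sqrt{-1}\,\theta}(t-3)^{-1}\bigr),\qquad0\leq\theta\leq2\pi .
\]
Hence every $\pi_1(M_k)$ is cyclic, and equals $H_1(M_k;\Z)$. For $k\geq3$ we have $H_2(M_k,W_k;\Z)=0$, so $s_k$ is bijective on $\pi_1$. The relative Hurewicz theorem, applied to universal covers, now gives the first assertion. For $k\leq2$ that assertion has already been checked.

Take as base point of $M_k$ a map $x_0(\sum_{i=1}^k(t-t_i)^{-1})$ with distinct $t_i$. The group $\pi_1(M_k)$ is generated by the loop that rotates the first residue. Interchanging two poles shows that this loop is homotopic to the one that rotates the last residue. The latter is the track of the homotopy $\phi\mapsto\phi*\phi_\theta$ from $s_k$ to itself. So $\pi_1(M_k)$ acts trivially on the image of $\pi_*(M_{k-1})$. Passing to the limit gives the second assertion.
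\end{proof}

We can now prove the main theorem.

\begin{Theorem}\label{Main}
For every simple, simply connected $G$ and every $k\geq0$, the map $\iota_k:M_k\rightarrow\Omega^3_kG$ is $(\kappa(k+1)-1)$-connected.
\end{Theorem}

\begin{proof}
The space $M_\infty$ is simple by Proposition \ref{connected}, and $\Omega^3_0G$ is simple because it is an $H$-space. A homology isomorphism between simple spaces is a weak equivalence \cite{Dror}. So $\iota_\infty$ is a weak equivalence by Theorem \ref{Stable}. By Proposition \ref{connected}, each of the maps $s_{k+1},s_{k+2},\dots$ is $(\kappa(k+1)-1)$-connected. Hence so is $M_k\rightarrow M_\infty$.
\end{proof}

The closed strata $\Phi_k$ also show that the range is optimal.

\begin{Theorem}\label{Sharp}
Suppose that $G$ is not of type $G_2$ or $F_4$. Then, for every $k\geq1$, the map $\iota_{k-1}$ is not surjective on homology in degree $\kappa k$, with coefficients in $\Z/2$ if $\kappa=1$ and in $\Q$ otherwise. In particular, it is not $\kappa k$-connected.
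\end{Theorem}

\begin{proof}
First suppose that $\kappa\neq1$. Then $\kappa=2m$ and $m'=m+1$. We use rational coefficients. In each of these cases $m+1$ is an exponent of $G$, so $\pi_{\kappa+3}(G)\otimes\Q\neq0$. Theorem \ref{Main} for $k=0$ and $k=1$, together with the Hurewicz theorem, gives $H_\kappa(M_1)\neq0$.

The complement $M_{0,1}$ of $\Phi_1$ is homotopy equivalent to $\Rat_1\simeq S^{\kappa+1}$. So $H^\kappa(M_1)$ is spanned by the classes of the components of $\Phi_1$ of codimension $m$. Choose such a component $C_1$ and a class $z\in H_\kappa(M_1)$ with intersection number $z\cdot C_1\neq0$.

Let $C_k\subset M_k$ be the closure of the set of all $\phi_1*\dots*\phi_k$, where the $\phi_i\in C_1$ have distinct poles. It is a subvariety of codimension $mk$. By \eqref{additive} it lies in $\Phi_k$, so it does not meet $W_k$. Its class therefore vanishes on the image of $s_k$.

On the other hand, choose disjoint discs $\Delta_1,\dots,\Delta_k$. Each inclusion $M_1(\Delta_i)\subset M_1$ is a homotopy equivalence, so we may represent $z$ in $M_1(\Delta_i)$. The intersection of $C_k$ with $M_1(\Delta_1)*\dots*M_1(\Delta_k)$ is $\prod_iC_1(\Delta_i)$. Hence
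\[
(z*\dots*z)\cdot C_k=(z\cdot C_1)^k\neq0 .
\]
So $s_k$ is not surjective on $H_{\kappa k}$. By Theorem \ref{Main}, $\iota_k$ is injective on $H_{\kappa k}$, since $\kappa k<\kappa(k+1)-1$. It follows that $\iota_{k-1}$ is not surjective on $H_{\kappa k}$.

Now let $G=Sp_{2n}$. Here we use the Dirac operator, as in \cite{AJ,San}. The index of the Dirac operator coupled to the standard representation gives the Bott map $\Omega^3G\rightarrow\Z\times BO$. This is an $H$-map and an isomorphism on $\pi_1=\Z/2$. By the Whitney formula, the Stiefel-Whitney class $w_k$ is nonzero on the $k$-th Pontryagin power of the generator of $H_1(\Omega_0^3G;\Z/2)$. On $M_{k-1}$ the cokernel of the Dirac operator vanishes, so the index is a real vector bundle of rank $k-1$. Thus $w_k$ is a nonzero class killed by $\iota_{k-1}^*$, and $\iota_{k-1}$ is not surjective on $H_k(-;\Z/2)$.
\end{proof}

We record what this says about the original question.

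\begin{Corollary}
The Atiyah-Jones conjecture holds for every simple, simply connected group, in particular for $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$. We have
\[
\pi_d(M_k)\cong\pi_{d+3}(G)\qquad\text{for }1\leq d\leq\kappa(k+1)-2 .
\]
If $G$ is not of type $G_2$ or $F_4$, the connectivity of $\iota_k$ is exactly $\kappa(k+1)-1$.
\end{Corollary}

\end{document}
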